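\documentclass[10pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\setlist[enumerate,1]{label=\textnormal{(\arabic*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\bfA}{\mathbf{A}}
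\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}

\title[Galois Groups of Irregular Connections]{Galois groups of irregular connections with prescribed formal types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 34M35, 14D20; Secondary: 12H05, 14H70}
\keywords{meromorphic connections, irregular singularities, formal types, differential Galois groups, spectral curves}

\begin{document}
\begin{abstract}
The irreducible rank $n$ connections on the projective line with given formal types depend on $d$ parameters, where $d$ can be read off from the formal types. We show that those whose differential Galois group is not a classical group in its standard representation depend on at most $(5d+2)/6$ parameters. The bound holds in every rank, with no restriction on slopes or ramification. It follows that, for $d>2$, the derived Galois group of a very general connection is $\mathrm{SL}_n$, $\mathrm{Sp}_n$ or $\mathrm{SO}_n$, and we determine from the formal types which one occurs. The proof passes to a wild Higgs bundle and studies the motion of its spectral curve.
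\end{abstract}
\maketitle

\section{Introduction}

The formal behavior of a linear differential equation at a singular point can be computed algebraically, while its global invariants are transcendental. A basic problem is to find out how far the former determines the latter. Fix a finite set $S\subset\proj^1(\C)$ containing $\infty$, with complement $U$. At each $s\in S$, fix a \emph{formal type} $A_s$, that is, an isomorphism class of rank $n\ge2$ connections over the field of Laurent series. The connections on $U$ with formal types $\bfA=(A_s)$ vary in moduli spaces. Bremer and Sage \cite{BS} constructed such spaces explicitly for a large class of possibly ramified formal types. The Deligne--Simpson problem asks when they contain an irreducible connection; see \cite{CBH,Shu} for regular singularities and \cite{JY} for some irregular ones. The next invariant to ask for is the differential Galois group. It governs the algebraic relations among solutions, and in the geometric Langlands program it detects functorial lifts from smaller groups.

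This group is known for several special families. These include the hypergeometric and generalized Airy equations \cite{BH,Ka1,Ka2}, the Frenkel--Gross connection \cite{FG}, and the Coxeter connections studied by Kamgarpour and Sage \cite{KS}. In these cases, one singular point supplies a pseudoreflection or a large exponential torus, and few groups contain one. Arbitrary formal types supply nothing of the kind. A different approach is to compare the deformations of a connection inside its Galois group with all of its deformations. Larsen, Lubotzky and Marion \cite{LLM} do this case by case for representations of triangle groups obtained from the principal $\mathrm{PGL}_2$. In this paper, we make the comparison for all irreducible subgroups of $\mathrm{GL}_n$ and all formal types at once.

For a connection $W$ on $U$, let $H^i(W)$ be the de Rham cohomology of its middle extension to $\proj^1$. Write $h^i(W)$ for the dimensions and $\chi(W)$ for the Euler characteristic. Let $V$ be irreducible, with differential Galois group $H\subset\mathrm{GL}_n(\C)$, and put $\fh=(\Lie H+\C)\cap\fsl_n$. We also regard $\fh$ as a subconnection of $\End V$, and we set
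\[
d(V)=h^1(\End V),\qquad e(V)=h^1(\fh).
\]
The number $d(V)=2-\chi(\End V)$ depends only on $\bfA$ and is the dimension of the moduli space. The number $e(V)$ counts the deformations that stay inside $\C^\times H$. We call $V$ \emph{classical} if $\fh$ is $\fsl_n$, $\fsp_n$ or $\fso_n$ (with $n\ge3$ in the last case).

\begin{theorem}\label{main}
If an irreducible connection $V$ on $U$ is not classical, then
\[
e(V)-2\le\tfrac56\,\bigl(d(V)-2\bigr).
\]
\end{theorem}

The \emph{number of moduli} of a family of connections is the generic rank of its Kodaira--Spencer map. A family of type $\bfA$ is \emph{complete} if it has $d$ moduli (see Section~\ref{families}).

\begin{theorem}\label{generic}
Let $V$ be irreducible with formal types $\bfA$, and let $d=d(V)$.
\begin{enumerate}
\item A family of type $\bfA$ whose very general member is not classical has at most $(5d+2)/6$ moduli.
\item Suppose that $d>2$. Then $V$ belongs to a complete family. For the very general member of any complete family of type $\bfA$, the derived group of $H^\circ$ is
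\begin{itemize}
\item $\mathrm{Sp}_n$, if $\chi(\Lambda^2V\otimes M)>0$ for some rank one connection $M$ on $U$;
\item $\mathrm{SO}_n$, if $\chi(\Sym^2V\otimes M)>0$ for some such $M$;
\item $\mathrm{SL}_n$ otherwise.
\end{itemize}
\end{enumerate}
\end{theorem}

These results have several consequences.
\begin{enumerate}
\item The nonclassical connections have codimension at least $(d-2)/6$ in the moduli space, whatever the rank.
\item For $d>2$, the generic group is computed from the formal types by the local formula \eqref{EP}. In particular, it is the same on all components.
\item For $d>2$, the inverse Galois problem with prescribed formal types reduces to the Deligne--Simpson problem. For instance, suppose that an irreducible solution exists and that some $A_s$ is not self-dual up to a rank one twist. Then there is a solution whose Galois group contains $\mathrm{SL}_n$.
\end{enumerate}
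The hypothesis $d>2$ is necessary (Remark~\ref{examples}). We do not determine the generic group when $d\le2$, and we do not claim that the constant $5/6$ is optimal.

The paper is organized as follows. In Section~\ref{connections}, we deduce Theorem~\ref{generic} from Theorem~\ref{main}, and we reduce the latter to the case where $\fh$ acts irreducibly. In Section~\ref{higgs}, we replace $V$ by a Higgs bundle whose spectral curve moves with at least $e/2$ parameters. Section~\ref{spectral} contains the main estimate: either the motion of the branch points puts $\diag(1,-1,0,\dots,0)$ in $\fh$, or the spectral curve has large self-intersection. We finish the proof in Section~\ref{proof}.

The method is suggested by the theory of linear systems on K3 surfaces \cite{SD} and on the rational surfaces that Rains attaches to differential equations \cite{Ra}. Lemma~\ref{basic}(3) is a form of Mukai's lemma \cite{Mu}, and Proposition~\ref{isotropy} is a form of the isotropy of Hitchin fibers \cite{Fa}. We prove both, since we need them for arbitrary ramification. The obstruction in Theorem~\ref{generic}(2) is the irregular version of Scott's inequality \cite{Sc}.

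\section{Connections}\label{connections}

\subsection{The Euler form}

We will also use connections $W$ on connected finite \'etale covers of $U$. Suppose that the compactified cover has genus $\gamma$ and boundary $S'$. We recall some facts from \cite[\S2.9]{Ka2} and \cite{Ar,BE}. The space $H^0(W)$ consists of the horizontal sections, and $H^2(W)$ is dual to $H^0(W^\vee)$. The space $H^1(W)$ consists of the de Rham classes that vanish on the punctured formal disks. These spaces are unchanged by pushforward to $U$, and $h^1(W)$ is even if $W$ is orthogonal. Finally,
\begin{equation}\label{EP}
\chi(W)=(2-2\gamma-|S'|)\rk W+\sum_{s\in S'}\bigl(\dim H^0(\widehat W_s)-\Irr_sW\bigr),
\end{equation}
where $\widehat W_s$ is the formal completion and $\Irr_s$ is the irregularity.

Call a pairing on objects of positive rank \emph{Lorentzian} if, on any finite set of objects, it has the form $\la A,B\ra=c\rk A\rk B-(u(A),u(B))$, where $u$ takes values in a Euclidean space. If $a=\rk A$ and $b=\rk B$, then
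\begin{equation}\label{lorentz}
2ab\la A,B\ra=b^2\la A,A\ra+a^2\la B,B\ra+|b\,u(A)-a\,u(B)|^2 .
\end{equation}
Thus, if $\la A,A\ra$ and $\la B,B\ra$ are nonnegative, then $\la A,B\ra$ is at least their geometric mean. It is positive if one of them is.

\begin{lemma}\label{lor}
The pairing $\la A,B\ra=-\chi(\Hom(A,B))$ is Lorentzian.
\end{lemma}
\begin{proof}
We examine the local terms of \eqref{EP}. For $r>0$, identify two exponential factors if their difference has a pole of order less than $r$. Let $a_{r,c}$ and $b_{r,c}$ be the multiplicities of a class $c$ in $\widehat A_s$ and $\widehat B_s$. For $R$ large,
\[
\Irr_s\Hom(A,B)=R\rk A\rk B-\int_0^R\sum_c a_{r,c}b_{r,c}\,dr .
\]
Next, an indecomposable formal connection is determined by its length and its unique composition factor $I$. Let $a_{I,j}$ count the summands of $\widehat A_s$ with factor $I$ and length at least $j$, and define $b_{I,j}$ likewise. Then $\dim\Hom(\widehat A_s,\widehat B_s)=\sum_{I,j}a_{I,j}b_{I,j}$. Both sums are inner products.
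\end{proof}

\subsection{Families}\label{families}

A \emph{family of type $\bfA$} is a relative connection on $U\times B$, with $B$ an irreducible variety, such that every member $V_b$ has formal types $\bfA$ and the very general member is irreducible.

\begin{lemma}\label{ks}
Every irreducible connection belongs to a complete family. In any family of type $\bfA$, the Kodaira--Spencer map at a very general point $b$ takes values in $H^1(\fh)\subset H^1(\End V_b)$.
\end{lemma}
\begin{proof}
Extend $V$ to a bundle on $\proj^1$ with poles of order at most $r\ge1$. For $N$ large, the formal type at $s$ depends only on the connection matrix modulo $t^N$, where $t$ is a local parameter \cite{BV}. Consider bundles with connection that have the same determinant as $V$, together with trivializations modulo $t^{N+r}$ along $S$ in which the matrix agrees with that of $V$ modulo $t^N$. They form an algebraic stack with deformation complex
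\[
\nabla\colon\End_0(-(N+r)S)\to\End_0\otimes\Omega(-NS),
\]
where $\End_0$ denotes traceless endomorphisms. At $V$, the obstruction space is dual to a space of horizontal sections of $\End_0V$. It vanishes, so the stack is smooth there. The first hypercohomology surjects onto $H^1(\End V_b)$ at every point: a class in the latter has a primitive on each punctured disk, and one uses these primitives to reglue the bundle. A connected smooth chart through $V$ is therefore a complete family. Its very general member is irreducible because subconnections specialize.

For the second statement, let $k\subset\C$ be a countable algebraically closed field of definition for the family and for $\bfA$. If $b$ is generic over $k$, the tangent vectors at $b$ come from derivations $D\in\Der(\C/k)$. The Kodaira--Spencer class is represented by $[\widetilde D,\nabla]$ for any lift $\widetilde D$ of $D$ to $V_b$. It vanishes on the punctured disks, since $\bfA$ is defined over $k$. The group $H$ is reductive, so it is conjugate to a group defined over $\overline\Q$ \cite{Ma}. As $U$ is affine, $D$ lifts equivariantly to the $H$-torsor underlying $V_b$. For this lift, $[\widetilde D,\nabla]$ takes values in $\Lie H\subset\cO\oplus\fh$, and $H^1(\cO)=0$.
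\end{proof}

\begin{proof}[Proof of Theorem~\ref{generic}, assuming Theorem~\ref{main}]
The first part follows from Lemma~\ref{ks}. If $d>2$, then $(5d+2)/6<d$. Hence the very general member $V_b$ of a complete family is classical, and $e(V_b)=d$.

Suppose that $\fh=\fsp_n$. Then $H$ preserves an alternating form up to scalars, so $\Lambda^2V_b\otimes M\cong\cO\oplus\End_0V_b/\fh$ for some $M$. The second summand has no cohomology, so $\chi(\Lambda^2V_b\otimes M)=2$. Conversely, if this Euler characteristic is positive, the semisimple connection $\Lambda^2V_b\otimes M$ has a horizontal section. Then $\fh\subset\fsp_n$, and equality holds because $V_b$ is classical. The orthogonal case is the same. By \eqref{EP}, we may replace $V_b$ by $V$ in these Euler characteristics.
\end{proof}

\begin{rmk}\label{examples}
Push forward a general rank one local system from an elliptic double cover of $\proj^1$. This gives a complete family with $d=2$ whose Galois groups normalize a torus. For rigid connections with group $G_2$, see \cite{FG,Ka2}.
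\end{rmk}

\subsection{A reduction}

Since $e=e(V)$ is even and at most $d=d(V)$, Theorem~\ref{main} is trivial unless $e\ge4$.

\begin{proposition}\label{reduction}
Suppose that $e\ge4$ and $d-2<\frac65(e-2)$. Then $\fh$ is semisimple and acts irreducibly. Moreover, $H^1(\rho)\ne0$ for every minimal $H$-stable ideal $\rho\subset\fh$.
\end{proposition}
\begin{proof}
Suppose first that $H$ is imprimitive. Then $V=\pi_*V'$ for a connected \'etale cover $\pi$ of degree greater than one, and $\pi^*V=V'\oplus V''$. Write $V''$ as a sum of irreducible connections $B$. None of them is isomorphic to $V'$, so $\la V',B\ra\ge0$. Since $\fh\subset\pi_*\End V'$, we have $\la V',V'\ra\ge e-2>0$.

The map $\fh\to\bigoplus_B\pi_*\End B$ is injective. Indeed, its kernel is $H$-stable and kills all blocks but one, so it kills every block. Hence the even numbers $e_B=h^1(\End B)=\la B,B\ra+2$ have sum at least $e$. If $e_B>0$, then Lemma~\ref{lor} gives
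\[
\la V',B\ra\ge\max\bigl(1,\min(e,e_B)-2\bigr)\ge\tfrac12\min(e,e_B).
\]
Therefore $d-2=\la V',V'\ra+\la V',V''\ra\ge e-2+e/2$, a contradiction.

Thus $H$ is primitive. By Clifford theory, $\fh$ is semisimple, and $V$ is isotypic under every $H$-stable ideal. Let $\fh_1$ be the sum of the minimal $H$-stable ideals $\rho$ with $H^1(\rho)\ne0$, so that $h^1(\fh_1)=e$. Then $\End V=\mathcal A\otimes\mathcal B$, where $\mathcal A$ is the matrix algebra generated by $\fh_1$ and $\mathcal B$ is its commutant. Since $U$ is an affine curve, $\mathcal A=\End A$ for an irreducible connection $A$, and $d-2=\la A,A\otimes\mathcal B\ra$.

The algebra $\fh_1$ preserves each irreducible summand $B$ of $A\otimes\mathcal B$ and acts faithfully on it. Hence $\la B,B\ra\ge e-2$, and likewise $\la A,A\ra\ge e-2$. It follows that $\la A,B\ra\ge e-2$. If $\mathcal B\ne\cO$, there are at least two summands, and $d-2\ge2(e-2)$. So $\fh_1$ acts irreducibly, which forces $\fh_1=\fh$.
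\end{proof}

\section{Filtered Higgs Bundles}\label{higgs}

\subsection{Strict Higgs bundles}

Let $K\supset\C$ be algebraically closed. A \emph{norm} on a $K((t))$-vector space is a function of the form $v(\sum f_ie_i)=\min(\ord f_i+r_i)$, for some real numbers $r_i$ and some basis $(e_i)$, which is then called \emph{orthogonal}. Equivalently, it is a lattice chain with real indices. Norms pass to duals, tensor products, subspaces, quotients and finite extensions of the field. Every flag has an adapted orthogonal basis. We measure one-forms by setting $v(dt/t)=0$.

\begin{definition}
A \emph{good} Higgs bundle over $K$ is a vector bundle $E$ on $U_K$, with a Higgs field $\theta$ and a norm on each completion $\widehat E_s$, subject to the following condition. Over some extension $K((t^{1/N}))$, there is a $\theta$-stable orthogonal decomposition $\widehat E_s=\bigoplus E_q$, indexed by $q\in\C[t^{-1/N}]\,dt/t$, such that $\theta-q$ does not decrease the norm on $E_q$ and is nilpotent on $\gr E_q$. The bundle is \emph{strict} if $\theta-q$ vanishes on each $\gr E_q$.
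\end{definition}

For a good bundle $W$, let $\cC^0\xrightarrow{\theta}\cC^1$ be the complex on $\proj^1$ that equals $W\to W\otimes\Omega$ on $U$ and is given at $s\in S$ by
\[
\cC^0=\{w\mid v(w)\ge0,\ v(\theta w)>0\},\qquad \cC^1=\{\varphi\mid v(\varphi)>0\}.
\]
We write $\HH^i(W)$, $h^i(W)$ and $\chi(W)$ for its hypercohomology, Betti numbers and Euler characteristic. Its Serre dual is the complex for $W^\vee$ given at $s$ by $\{v\ge0\}\to\cC^1+\theta\{v\ge0\}$. This contains $\cC^\bullet(W^\vee)$ as a quasi-isomorphic subcomplex, so $\HH^i(W)$ is dual to $\HH^{2-i}(W^\vee)$. Riemann--Roch gives
\begin{equation}\label{EPH}
\chi(W)=(2-|S|)\rk W+\sum_s\bigl(\dim\ker(\theta|\gr_0W_0)-\Irr_sW\bigr).
\end{equation}
Here $W_0\subset\widehat W_s$ is the summand with $q=0$, and $\Irr_sW=-\sum_{q\ne0}v(q)\dim W_q$.

Invariant subbundles, quotients and $\Hom$'s of strict bundles are strict. On a strict bundle, $\cC^0$ is defined by $v\ge0$ on $W_0$ and by $v>-v(q)$ on $W_q$ for $q\neq0$. Hence $\cC^\bullet$ is exact on strict bundles.

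Let $\cK$ and $\cQ$ be the kernel and cokernel of $\cC^\bullet(\End E)$. There is an exact sequence
\[
0\to H^1(\cK)\to\HH^1(\End E)\to H^0(\cQ)\to0,
\]
and duality gives $\cQ/\cQ_{\mathrm{tors}}\cong\cK^\vee\otimes\Omega$. Therefore
\begin{equation}\label{half}
h^1(\End E)=2\,h^0(\cQ/\cQ_{\mathrm{tors}})+h^0(\cQ_{\mathrm{tors}})=2\,h^1(\cK)+h^0(\cQ_{\mathrm{tors}}).
\end{equation}
The same holds for any orthogonal direct summand of $\End E$.

Let $x$ be the coordinate on $U$, and write the eigenvalues of $\theta$ as $\lambda=y\,dx$. Each irreducible factor of the characteristic polynomial defines a curve in $U\times\mathbb A^1$, called a \emph{spectral component}. We use the same letter for a component and for its smooth projective model. We call $E$ \emph{integral} if its characteristic polynomial is irreducible. Every strict bundle has a filtration with integral quotients.

\begin{lemma}\label{basic}
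Let $E$ be strict.
\begin{enumerate}
\item The pairing $\la E,E'\ra=-\chi(\Hom(E,E'))$ on strict bundles is Lorentzian and is additive in exact sequences.
\item We have $h^1(\End E)\ge2\sum g(C_j)$, summed over the spectral components. If $E$ is integral with spectral curve $C$, then $\la E,E\ra\ge2g(C)-2$.
\item If $F\subset E$ is a sum of generalized eigenbundles, then
\[
h^1(\End E)\ge h^1(\End F)+h^1(\End(E/F)).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The irregularity in \eqref{EPH} is treated as in Lemma~\ref{lor}. The other local term is $\dim\gr_0\Hom(E,E')_0$. This is the inner product of the dimension vectors of the $\gr E_q$ and $\gr E'_q$, taken up to the Galois action and periodicity. This proves (1).

Sections of $\cK$ preserve a lattice, so their traces on the generalized eigenspaces are regular functions on the $C_j$. The resulting map from $\cK$ to the direct image of $\bigoplus\cO_{C_j}$ is generically surjective, hence surjective on $H^1$. If $E$ is integral, it is also injective, so $h^0(\End E)=1$. Now (2) follows from \eqref{half}.

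For (3), let $\End^+\subset\End E$ be the stabilizer of $F$. Since $\HH^0(\Hom(F,E/F))=0$, the space $\HH^1(\End^+)$ injects into $\HH^1(\End E)$. Dually, $\HH^2(\Hom(E/F,F))=0$, so $\HH^1(\End^+)$ surjects onto $\HH^1(\End F)\oplus\HH^1(\End(E/F))$.
\end{proof}

\subsection{Variations}

Let $E$ be strict. A derivation $D\in\Der(K/\C)$ extends uniquely to $\overline{K(x)}$ with $Dx=0$. We call $D\lambda=(Dy)\,dx$ the \emph{variation} of the spectral curve along $D$. It is a one-form on each spectral component. We also regard it as an endomorphism-valued form, acting by $D\lambda_i$ on the generalized eigenspace of $\lambda_i$.

\begin{lemma}\label{holo}
The form $D\lambda$ is holomorphic on each spectral component $C$. If $x_0\in U(K)$ and $Dx_0=0$, then $D\lambda$ vanishes on the ramification divisor of $C$ over $x_0$.
\end{lemma}
\begin{proof}
At a point over $x_0$, write $x-x_0=u^m$, and let $D_0$ apply $D$ to the coefficients of series in $u$. Then $D\lambda=(D_0y)\,dx-(Dx_0)\,dy$. This is holomorphic, and it is divisible by $u^{m-1}$ if $Dx_0=0$. At a point over $s\in S$, we have $\lambda=q+f(u)\,du/u$ with $f(0)=0$, and $Dq=0$.
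\end{proof}

Choose a lift of $D$ to $E$ over $U$. At each $s$, choose a lift $\widetilde D$ to $\widehat E_s$ that does not decrease the norm and satisfies $v([\widetilde D,\theta])>0$. For example, take the lift that kills an orthogonal basis adapted to the $E_q$, and average it over the Galois group. The differences of these lifts and their commutators with $\theta$ form a \v Cech cocycle. We denote its class by $\kappa(D)\in\HH^1(\End E)$.

The image of $\kappa(D)$ in $H^0(\cQ)$ is represented locally by $[\widetilde D,\theta]$. At the generic point, we may use a lift that kills a Jordan basis. So the image is represented there by $D\lambda$. Taking traces on generalized eigenspaces, we see that it is a torsion section if and only if $D\lambda=0$.

\begin{proposition}\label{isotropy}
The torsion of $\cQ$ at any point carries a natural nondegenerate alternating form. If $D_1\lambda=D_2\lambda=0$, then the images of $\kappa(D_1)$ and $\kappa(D_2)$ are orthogonal for this form.
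\end{proposition}
\begin{proof}
A torsion class is represented by $[\theta,\xi]\in\cC^1$, where $\xi$ is an endomorphism over the completed local field. The form is
\[
(\xi_1,\xi_2)=\Res\Tr([\theta,\xi_1]\xi_2)=\Res\Tr(\theta[\xi_1,\xi_2]).
\]
It does not change if $\xi_i$ is altered by an element of $\cC^0$ or of the centralizer of $\theta$. Let $\Lambda$ be the annihilator of $\cC^1$; this is $\{v\ge0\}$ at a point of $S$ and $\cC^0$ elsewhere. The admissible $\xi$ form the annihilator of $[\theta,\Lambda]$. So if $\xi$ is in the radical, then $[\theta,\xi]=[\theta,a]$ with $a\in\Lambda$. Necessarily $a\in\cC^0$, and the class is zero.

To prove orthogonality, we may extend the local field so that it contains the eigenvalues. This only multiplies the form by the degree. The derivations $D_i$ preserve the ring of integers of the extension. Indeed, they kill the characteristic polynomial, so they kill the branch points, and no extension is needed at other points.

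Choose a Jordan basis for $\theta$, and let $D_i'$ be the lift that kills it. Then $[D_i',\theta]=0$. Choose also an orthogonal basis adapted to the same flag, and let $D_i''$ be the lift that kills it. (At a point of $S$, we make both choices in each $E_q$. At a point of $U$, we take a basis of the lattice.) Since $E$ is strict, $[D''_i,\theta]$ lies in $\cC^1$, and $D_i''$ differs from the original lift by an element of $\cC^0$. The class of $\kappa(D_i)$ is therefore represented by $[D_i'',\theta]=[\theta,\xi_i]$, where $\xi_i=D_i'-D_i''$. The matrices $\theta$, $\xi_1$ and $\xi_2$ are all upper triangular, so $\Tr(\theta[\xi_1,\xi_2])=0$.
\end{proof}

\subsection{The Higgs bundle of a connection}

We use wild nonabelian Hodge theory \cite{Si,Sa,BB} in the form given by Mochizuki, which allows ramification; see \cite[Theorem~16.1.1]{Mo1} and \cite[Theorem~1.1]{Mo2}. We apply it to connections with their Deligne--Malgrange filtrations.

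\begin{theorem}\label{NAH}
Harmonic metrics define a fully faithful tensor functor from semisimple connections on $U$ to good Higgs bundles over $\C$, which preserves the underlying $C^\infty$ bundle. It multiplies the irregular values by a fixed nonzero constant. It matches the unipotent part of the formal monodromy on the regular summand, at the eigenvalue $1$, with the action of $\theta$ on $\gr_0W_0$.
\end{theorem}

Here, matching means that the Jordan block sizes agree. By \eqref{EP} and \eqref{EPH}, the functor preserves $\chi$. It preserves $h^0$ and $h^2$ by full faithfulness and duality, so it also preserves $h^1$.

\begin{proposition}\label{model}
Let $V$ satisfy the conclusion of Proposition~\ref{reduction}. There is a strict Higgs bundle $E$ of rank $n$ over some field $K$ with the following properties.
\begin{enumerate}
\item We have $h^0(\End E)=1$ and $h^1(\End E)=d$.
\item In a suitable basis of $E$ over $\overline{K(x)}$, all the variations $D\lambda/dx$ lie in $\ft\otimes\overline{K(x)}$, where $\ft\subset\fh$ is a Cartan subalgebra of diagonal matrices.
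\item The $K$-vector space $A$ of variations has dimension at least $e/2$. If it lies in a simple ideal of $\fh$, then $\fh$ is simple.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $E^0$ be the Higgs bundle of $V$. It has an orthogonal decomposition $\End E^0=\cO\oplus\fh\oplus\fm$, and $\fh$ is the sum of the minimal $H$-stable ideals $\rho$. The Higgs field kills all $H$-invariant tensors, so its traceless part takes values in $\fh$.

The complex $\cC^\bullet(\fh)$ is a sheaf of differential graded Lie algebras. It governs the deformations of $E^0$ in which one reglues by exponentials of sections of $\cC^0(\fh)$ and adds sections of $\cC^1(\fh)$ to $\theta$. Since $h^0(\fh)=h^2(\fh)=0$, there is a universal such deformation over $R=\C[[b_1,\dots,b_e]]$. By Grothendieck's existence theorem, it is algebraic on $\proj^1_R$, together with its lattice chains and the decomposition of its endomorphism bundle.

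Let $K$ be an algebraic closure of the fraction field of $R$, and let $E$ be the fiber over $K$. At each $s$, the Higgs field has changed only by a term of positive norm. By Hensel's lemma, $E$ is good with the same graded data as $E^0$. By cohomology and base change, $\HH^1(\fh)$ and $\HH^1(\fm)$ are free over $R$, and the other hypercohomology groups of $\fh$ and $\fm$ vanish. This gives (1). By universality, the classes $\kappa(\partial/\partial b_i)$ form a basis of $\HH^1(\fh)$.

We now make $E$ strict. Let $\nu$ be the nilpotent operator induced by $\theta-q$ on $\gr E_q$. Refine the norm by lowering its values on the $j$th step of the flag $(\ker\nu^j)$ by $j\epsilon$, for a small $\epsilon>0$. The old complex $\cC^\bullet(\End E)$ is a subcomplex of the new one. On the blocks $\Hom(E_q,E_{q'})$ with $q\ne q'$, both are locally acyclic. On the other blocks, the quotient is a sum of maps $\operatorname{ad}\nu\colon\mathfrak p/\mathfrak z\to\mathfrak n$. Here $\mathfrak p$ is the stabilizer of the flag, $\mathfrak n$ is its nilradical, and $\mathfrak z$ is the centralizer of $\nu$. These maps are bijective. Hence $\cK$, $\cQ$, the hypercohomology and $\kappa$ are unchanged.

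Over $\overline{K(x)}$, the subalgebra $\fh\subset\End E$ is conjugate to the original one, because semisimple subalgebras are rigid. The trace of $\theta$ is defined over $\C$, and the semisimple part of its traceless part can be conjugated into $\ft$. Since $\ft$ is cut out by linear equations over $\Q$, applying $D$ gives (2).

Let $\cQ_\rho$ be the summand of $\cQ$ corresponding to $\rho$. Every section of $\cQ_\rho$ is the image of some $\kappa(D)$. By Proposition~\ref{isotropy}, its torsion is both nondegenerate and isotropic, hence zero. By \eqref{half}, $H^0(\cQ_\rho)$ has dimension $h^1(\rho)/2>0$, and it consists of classes of variations. Thus $\dim A\ge e/2$, and $A$ projects nontrivially to every $\rho$.

Finally, the simple ideals of $\rho$ form a connected \'etale cover of $U$. This cover depends only on the $C^\infty$ bundle of Lie algebras, and it is constant in the deformation. The elements of $A$ are defined over $K(x)$. So a simple ideal containing $A$ is one of the $\rho$, and then there are no others.
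\end{proof}

\section{Spectral Curves}\label{spectral}

Fix an algebraically closed field $K'$ with $\C\subset K'\subset K$. The \emph{variations over $K'$} of a spectral component $C$ are the forms $D\lambda$ on $C$ with $D\in\Der(K/K')$. They all vanish exactly when $C$ is defined over $K'$. The goal of this section is the following estimate.

\begin{proposition}\label{estimate}
Let $N$ be an integral strict bundle of rank $\ell$ with spectral curve $C$. Suppose that its space $A'$ of variations over $K'$ has dimension $a'\ge2$. For $\omega\in A'$, let $\omega_1,\dots,\omega_\ell$ be its values on the sheets of $C$. Let $\fa\subset\Q^\ell$ be the smallest subspace whose extension of scalars contains all the vectors $(\omega_i/dx)_i$. Then either $\fa$ contains a vector with exactly two nonzero entries, or
\[
\la N,N\ra\ge\tfrac{12}{5}(a'-1).
\]
\end{proposition}

\subsection{Lemmas}

Let $\Sigma$ be an irreducible surface over $K'$. An irreducible curve in $\Sigma_K$ that is not defined over $K'$ is the generic member of a family of curves on $\Sigma$. Given finitely many such families, there is a smooth projective model of $\Sigma$ on which they have no base points. Indeed, blowing up a base point lowers a self-intersection number, which stays nonnegative. We write $C\cdot C'$ for the intersection number on this model. It counts the intersections of two independent generic members, and these lie in any prescribed dense open subset of $\Sigma$. By the Hodge index theorem, $(C\cdot C')^2\ge C^2\,C'^2$, and $C\cdot C'>0$ if $C^2>0$.

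\begin{lemma}\label{intersect}
Let $N$ and $N'$ be integral strict bundles whose spectral curves $C$ and $C'$ are not defined over $K'$. Let $\alpha$ be the dimension of the space of variations of $C$ over $K'$.
\begin{enumerate}
\item We have $\la N,N'\ra\ge C\cdot C'$.
\item Let $Y\to\proj^1$ be a connected cover defined over $K'$, possibly trivial. If $Z\subset Y\times\mathbb A^1$ is a component of the preimage of $C$, of degree $\delta$ over $C$, then $Z^2\ge2\delta(\alpha-1)$.
\item If $C^2>0$, then $C\cdot C'\ge2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Enlarge $K$, and replace $N'$ by a conjugate over $K'$ that is independent of $N$. By \eqref{EPH}, this does not change $\la N,N'\ra$. Now $\theta$ is generically invertible on $\Hom(N,N')$, so $\la N,N'\ra$ is the length of its cokernel. Over $U$, its determinant is the resultant of the two characteristic polynomials. This proves (1).

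By Lemma~\ref{holo} and Clifford's theorem, the moving part of the linear series of variations has degree at least $2(\alpha-1)$. A general variation therefore has at least $2\delta(\alpha-1)$ simple zeros on $Z$, away from any given finite set. If we move $Z$ in the corresponding direction, each of these zeros gives a transversal intersection point of $Z$ with the nearby member. This proves (2).

On a rational surface, the members of the family of $C$ are linearly equivalent. They cut out a linear series of positive degree on $C'$ without base points. Since $C'$ carries a nonzero holomorphic form, the degree is at least $2$.
\end{proof}

\begin{lemma}\label{reflection}
Let $W$ be a finite reflection group on a rational vector space $\fa$, and let $O\subset\fa^*$ be a nontrivial orbit. Suppose that each reflection moves exactly four points of $O$. Then some vector of $\fa$ is nonzero on exactly two points of $O$.
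\end{lemma}
\begin{proof}
Fix $\mu\in O$, and let $s_1,\dots,s_r$ be the reflections that move it. Suppose that two of them commute. Then both move the same four points, and on these points their roots take values $(c,-c,c,-c)$ and $(c',c',-c',-c')$. A combination of the two roots is the required vector.

Otherwise, any two of them generate a dihedral group of order $2m$, with $m\in\{3,4,6\}$. Its nontrivial orbits in $O$ have size $m$, since a reflection moves all $2m$ points of a free orbit. If $m=6$, some reflection moves all six points of such an orbit. If $m=4$, the two classes of reflections move $(2,4)$ or $(4,2)$ points of each such orbit, and these cannot add up to $(4,4)$. Hence $m=3$.

It follows that $s_i$ fixes $s_j\mu$ for $j\ne i$, and that any two of the $r+1$ points $\mu,s_1\mu,\dots,s_r\mu$ are exchanged by a reflection. Each point of $O$ is moved by just $r$ reflections, so these points make up all of $O$. But then $s_1$ moves only two points, a contradiction.
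\end{proof}

\subsection{Proof of the estimate}

\begin{proof}[Proof of Proposition~\ref{estimate}]
Assume that $\fa$ contains no vector with exactly two nonzero entries. Let $g$ be the genus of $C$, so that $\la N,N\ra\ge2g-2$. Let $\Gamma$ be the Galois group of the characteristic polynomial over $K(x)$. It permutes the sheets and preserves $\fa$.

Let $x_0\in U(K)$ be a branch point of $C$, with ramification divisor $R$. We call $x_0$ \emph{small} if $\deg R\le2$ and $R$ contains no base point of $A'$, and \emph{large} otherwise. If $D\lambda=0$, then $Dx_0=0$. Thus $D\lambda\mapsto Dx_0$ is a linear functional on $A'$. By Lemma~\ref{holo}, the forms in its kernel vanish on $R$. Choose large points whose functionals are a basis for the span of the functionals of all large points, and let $s$ be their number.

\emph{Step 1: the large points raise the genus.} Suppose that $s_1$ of the chosen points have $\deg R\ge3$. If $s_1\ge a'-1$, then some nonzero form in $A'$ has at least $3(a'-1)$ zeros, and we are done. Otherwise, the common kernel of these $s_1$ functionals has dimension $a'-s_1$. It vanishes on a divisor of degree at least $3s_1+(s-s_1)$, since each remaining chosen point lies under a base point. Clifford's theorem gives $2g-2-2s_1-s\ge2(a'-s_1-1)$. Hence
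\begin{equation}\label{b1}
\la N,N\ra\ge2(a'-1)+s .
\end{equation}

Let $\Gamma_0\subset\Gamma$ be the normal subgroup generated by the inertia groups over the small points.

\emph{Step 2: $\Gamma_0$ is not transitive on the sheets.} Let $K''$ be the algebraic closure in $K$ of the field generated over $K'$ by the large points. The variations over $K''$ form a space of dimension $a'-s$. We claim that
\begin{equation}\label{b2}
\la N,N\ra\ge4(a'-s-1).
\end{equation}
We may assume that $a'-s\ge2$. The fixed field of $\Gamma_0$ defines a Galois cover $Y\to\proj^1$, say of degree $m$. It is branched only over $S$ and the large points, so it is defined over $K''$. The preimage of $C$ in $Y\times\mathbb A^1$ has $r\ge2$ components $Z_i$, corresponding to the orbits of $\Gamma_0$. They are conjugate, and each has degree $m/r$ over $C$. We take intersection numbers over $K''$. By the Hodge index theorem and Lemma~\ref{intersect}(2),
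\[
m\,C^2=\sum_{i,j}Z_i\cdot Z_j\ge r^2Z_1^2\ge2rm(a'-s-1).
\]
Now \eqref{b2} follows from Lemma~\ref{intersect}(1). Adding $4/5$ of \eqref{b1} to $1/5$ of \eqref{b2} gives the estimate.

\emph{Step 3: $\Gamma_0$ is transitive.} Let $\sigma$ generate an inertia group over a small point. It is a transposition, a $3$-cycle or a double transposition. Since $R$ contains no base point, a general $\omega\in A'$ takes different values on the sheets in each nontrivial cycle of $\sigma$. In particular, $(\sigma-1)\fa$ is a nonzero $\sigma$-stable subspace of $\fa$. In the first two cases, it would contain a difference of two basis vectors; for a $3$-cycle, this is because its rational two-dimensional representation is irreducible. So $\sigma$ is a double transposition. For the same reason, $(\sigma-1)\fa$ is a line, and it is spanned by a vector with four nonzero entries.

Thus $\Gamma_0$ acts on $\fa$ through a reflection group, and every reflection in it is conjugate to one of the $\sigma$. The coordinate functions on $\fa$ form a single orbit. If they were distinct, Lemma~\ref{reflection} would contradict our assumption. So they define a system of blocks for $\Gamma$, of size at least two. This gives a map $C\to C_0$ of degree at least two, and the forms in $A'$ descend to $C_0$. By the Riemann--Hurwitz formula, $2g-2\ge2(2g(C_0)-2)\ge4(a'-1)$.
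\end{proof}

\section{Classical Groups}\label{proof}

\subsection{Recognition}

We need two ways to recognize the classical Lie algebras. In this subsection, $\fh\subset\fsl_n$ is semisimple and irreducible, with Cartan subalgebra $\ft$.

\begin{theorem}[{\cite[Theorem~1.2]{Ka2}}]\label{katz}
If $\fh$ contains $\diag(1,-1,0,\dots,0)$ in some basis, then $\fh$ is $\fsl_n$, $\fsp_n$ or $\fso_n$.
\end{theorem}

Let $u,v$ be nonzero elements of $\ft$, after any extension of scalars. We call them \emph{disjoint} if $uv=0$ as matrices. We call them \emph{complementary} if, in addition, no weight vanishes on both, and each has eigenvalues of the form $0,\pm c$.

\begin{lemma}\label{disjoint}
Suppose that $\fh$ is not $\fsl_n$, $\fsp_n$ or $\fso_n$, and that $u$ and $v$ are disjoint. Then either they are complementary, or $\fh$ is not simple and they lie in the same simple ideal.
\end{lemma}
\begin{proof}
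Suppose first that $u$ and $v$ do not lie in one simple ideal. Write $\fh=\fh'\oplus\fh''$, with components $u=u'+u''$ and $v=v'+v''$ such that $u'\ne0$ and $v''\ne0$. The weights are the sums of a weight of $\fh'$ and a weight of $\fh''$, and a linear function has mean zero on each set of weights. Hence $uv=0$ implies that $u'\otimes v''+v'\otimes u''=0$, and that $u'v'=-u''v''$ is constant. The first equation gives $v=c(u'-u'')$ with $c\ne0$. The second then shows that $u'^2=u''^2$ is a nonzero constant. So $u$ and $v$ are complementary.

It remains to treat simple $\fh$. The quadratic forms that vanish on all weights form a Weyl group submodule $I\subset\Sym^2\ft$. It is nonzero and contains no invariant form. This is impossible in type $A_1$. In type $A_2$ and the exceptional types, the complement of the invariants is irreducible and has no common real zero other than the origin. So these types do not occur either.

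For the other types, use the usual coordinates $x_i$ on weights. We take $\sum x_i=0$ in type $A$, and we treat $C_2$ as $B_2$. Except in type $D_4$, the complement of the invariants is the sum of two inequivalent irreducible modules. The first is spanned by the $x_i^2-x_j^2$. The second is spanned by the $(x_i-x_j)(x_k-x_l)$ with distinct indices in type $A$, and by the $x_ix_j$ with $i\neq j$ otherwise. In type $D_4$, there are three constituents, and triality carries each to the first module.

If $I$ contains the second module, every weight is a multiple of a weight of the standard representation. By considering root strings, we see that the representation is standard or dual to it, which is excluded. So we may assume that $I$ contains the first module. Then the coordinates of each weight have the same absolute value, and root strings show that this value is $1/2$. The representation is thus a spin representation or the middle exterior power of $\fsl_m$. In types $A_3$, $B_2$ and $D_4$, the image is $\fso_6$, $\fsp_4$ or $\fso_8$, which is excluded.

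In the remaining types, $I$ equals the first module, so $uv=\sum c_ix_i^2$ with $\sum c_i=0$. The rank of this form is the number of nonzero $c_i$, except when all $c_i$ are nonzero in type $A_{m-1}$. In that case, the rank is at least $m-2\ge4$. Since $uv$ has rank at most two, it is a multiple of some $x_i^2-x_j^2$. So $u$ and $v$ are multiples of $x_i\pm x_j$, and they are complementary.
\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $V$ is not classical, that $e\ge4$, and that $d-2<\frac65(e-2)$. By Proposition~\ref{reduction}, we may take $E$ and $A$ as in Proposition~\ref{model}. Put $a=\dim A\ge e/2$, so that $a\ge2$ and
\begin{equation}\label{hyp}
d-2<\tfrac{12}5(a-1).
\end{equation}
Let $C_1,\dots,C_k$ be the spectral components that are not defined over $\C$, and let $m_j$ be their multiplicities. Let $\alpha_j$ be the dimension of the image of $A$ in $H^0(C_j,\Omega)$, numbered so that $\alpha_1$ is the largest. Then $1\le\alpha_j\le g(C_j)$.

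Let $F\subset E$ be the sum of the generalized eigenbundles for $C_1,\dots,C_k$. Filter it with integral quotients; $m_j$ of these have spectral curve $C_j$. Any such quotient $N$ satisfies $\la N,N\ra\ge2\alpha_j-2\ge0$. By \eqref{lorentz}, all pairings between the quotients are nonnegative. For each $j$, choose one of them, $N_j$, with spectral curve $C_j$.

\emph{Case 1: $\alpha_1\ge2$.} We claim that, for $j>1$,
\[
2\la N_1,N_j\ra+\la N_j,N_j\ra\ge3\alpha_j.
\]
If $\alpha_j\ge2$, the left side is at least $6(\alpha_j-1)$ by \eqref{lorentz}. If $\alpha_j=1$, it is at least $4$ by Lemma~\ref{intersect}.

Let $A'\subset A$ be the space of variations supported on $C_1$. Its dimension is $a'\ge a-\sum_{j>1}\alpha_j$. It is the space of variations over the algebraic closure $K'$ of the field of definition of the other components. Let $T$ be the contribution to $\la F,F\ra$ of the quotients with spectral curve $C_1$. We show that $T\ge\frac{12}5(a'-1)$. This is clear if $a'\le1$. If $m_1\ge2$, then $T\ge4(2\alpha_1-2)$, which suffices. If $m_1=1$, then the space $\fa$ of Proposition~\ref{estimate}, extended by zero, lies in $\ft$. By Theorem~\ref{katz}, it contains no vector with exactly two nonzero entries. So Proposition~\ref{estimate} gives the bound.

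By Lemma~\ref{basic}(3), we now have
\[
d-2\ge h^1(\End F)-2\ge\la F,F\ra\ge\tfrac{12}5(a'-1)+3\sum_{j>1}\alpha_j\ge\tfrac{12}5(a-1).
\]
This contradicts \eqref{hyp}.

\emph{Case 2: all $\alpha_j=1$, and $k\ge3$.} Here $A$ is an $a$-dimensional subspace of $K^k$. Lemma~\ref{basic}(2) gives $d\ge2k$, so $k-a<(a-1)/5$ by \eqref{hyp}. Put $w=k-a+1$. Then $3w\le k$. This is clear if $k=a$, and otherwise it follows from $a>5(k-a)+1$.

Any $w$ components support a nonzero element of $A$. Moreover, $A$ has a basis of elements that are each supported on at most $w$ components. Given two basis elements $u$ and $u'$, choose a nonzero $v\in A$ supported on $w$ further components. Then $v$ is disjoint from both. It is complementary to neither, since $2w<k$. By Lemma~\ref{disjoint}, $\fh$ is not simple, and $u$, $u'$ and $v$ lie in the same simple ideal. So $A$ lies in a simple ideal, contrary to Proposition~\ref{model}(3).

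\emph{Case 3: all $\alpha_j=1$, and $k\le2$.} Now $k=a=2$, and $d=4$ by \eqref{hyp}. The space $A$ is spanned by variations supported on $C_1$ and on $C_2$. By Lemma~\ref{disjoint} and Proposition~\ref{model}(3), they are complementary. Thus $E$ has no other spectral components, and on each $C_j$ a variation takes at most two values on the sheets.

Let $F_1\subset E$ be the generalized eigenbundle for $C_1$, and let $F_2=E/F_1$. By Lemma~\ref{basic}, $h^1(\End F_j)=2$, so $\la F_j,F_j\ra\le0$. Hence all pairings between the integral quotients of $F_j$ vanish. By \eqref{lorentz}, these quotients pair in the same way with every strict bundle. Therefore
\[
2=\la E,E\ra=2m_1m_2\la N_1,N_2\ra,
\]
and $m_1=m_2=1$. Also, $C_j^2=0$ by Lemma~\ref{intersect}(1).

Let $P$ be the monic equation of $C_1$ over $K(x)$, with roots $y_1,\dots,y_\ell$, and let $K_0$ be its field of definition over $\C$. Since $C_1^2=0$, only one member of the family passes through a general point of the plane. This means that $K_0\subset\C(x,y_1)$. Let $J$ be the set of $i$ such that $Dy_i=Dy_1$ for all $D$, and put $z=\sum_{i\in J}(y_i-y_1)$. Every $D$ kills $z$, so $z$ is algebraic over $\C(x)$. In the Galois group of $P$ over $K_0(x)$, the stabilizer of $y_1$ fixes $z$. Hence $z\in\C(x,y_1)$, and it follows that $z\in\C(x)$.

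If $j\in J$, an element of the Galois group that takes $y_1$ to $y_j$ preserves both $J$ and $z$. This forces $y_j=y_1$. So a nonzero variation takes distinct values on the sheets of $C_1$. Thus $\ell\le2$, and $\ell=2$ because $C_1$ has positive genus. The same holds for $C_2$, so $n=4$. The algebra $\fh$ has rank at least two, and the irreducible subalgebras of $\fsl_4$ of rank at least two are $\fsl_4$, $\fsp_4$ and $\fso_4$. Hence $V$ is classical, which is the final contradiction.
\end{proof}

\end{document}
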